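# Smooth abelian surfaces of degree 20 in ℙ⁴

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth surfaces of degree 20 in ℙ⁴ that are birational to abelian surfaces. This disproves the conjecture that smooth surfaces in ℙ⁴ not of general type have degree at most 15. We also show that 20 is the largest possible degree for a surface birational to an abelian surface and invariant under the extended Heisenberg group. No computer calculation is used.

## 1. Known results and new results

We work over ℂ. Ellingsrud and Peskine [EP] proved that smooth surfaces in ℙ⁴ not of general type have bounded degree. Braun and Cook [BC] obtained the bound 66, and Decker and Schreyer [DS] the bound 52.

The known examples have much smaller degree. The main theorems of Aure, Decker, Hulek, Popescu and Ranestad [ADHPR2, Theorems 6.3 and 6.6] construct Heisenberg invariant bielliptic surfaces of degrees 10 and 15 from their Hartshorne–Rao modules. That paper treats three families in degree 15:

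- the bielliptic surfaces first found in [ADHPR1];
- the non-minimal abelian surfaces linked to the Horrocks–Mumford surfaces [HM], due to Ellingsrud and Peskine;
- Popescu's non-minimal abelian surfaces [P].

Its introduction records the conjecture that the precise bound is 15. To my knowledge, 15 has remained the largest known degree (see also [DS], [BEL]). The irregular families found later, in [ADS] and [AR], have degrees 8 and 12.

Let $\zeta$ be a primitive fifth root of unity. The Heisenberg group $\mathcal H=\langle\sigma,\tau\rangle$ and its extension $\mathcal H^e=\langle\sigma,\tau,\iota\rangle$ act on the coordinates $y_i$ $(i\in\mathbb Z/5)$ of ℙ⁴ by
$$\sigma y_i=y_{i+1},\qquad \tau y_i=\zeta^i y_i,\qquad \iota y_i=y_{-i}.$$
These are the groups $H_5$ and $G_5$ of [ADHPR2]. For a line bundle $\ell$ on an abelian surface, $K(\ell)$ denotes the group of translations preserving $\ell$.

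**Theorem A.** *Let $A$ be an abelian surface with a symmetric ample line bundle $\ell$ of type $(1,15)$ such that $\mathrm{NS}(A)=\mathbb Z\ell$. Let $G\cong(\mathbb Z/5)^2$ be the 5-torsion subgroup of $K(\ell)$. Let $\pi:X\to A$ be the blow-up of the 25 points of $G$, with exceptional divisor $E$. Then*
$$H=\pi^*\ell^{\otimes2}(-2E)$$
*is very ample and $h^0(H)=5$. It embeds $X$ in ℙ⁴ as a smooth $\mathcal H^e$-invariant surface of degree 20, sectional genus 36, irregularity 2 and Kodaira dimension 0. The 25 exceptional curves are conics.*

A very general $(1,15)$-polarized abelian surface satisfies the hypothesis, so these surfaces have three moduli. Thus **the conjectured bound 15 is false**, and the true bound lies between 20 and 52.

The next theorem shows that the construction is optimal in its symmetry class.

**Theorem B.** *Let $X\subset\mathbb P^4$ be a smooth $\mathcal H^e$-invariant surface birational to an abelian surface $A$. Then $\deg X\in\{10,15,20\}$. If $\deg X=20$, then for a suitable origin, $A$ has a symmetric line bundle $\ell$ of type $(1,15)$ such that $X$ is the blow-up of the 5-torsion subgroup of $K(\ell)$ and $\mathcal O_X(1)=\pi^*\ell^{\otimes2}(-2E)$.*

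We also obtain the following information on the Hartshorne–Rao modules. We do not determine their minimal free resolutions.

**Proposition C.** *A surface $X$ as in Theorem A lies on no quartic, and $H^1(\mathcal I_X(5))\ne0$. Moreover $H^2(\mathcal I_X(k))\neq0$ exactly for $0\le k\le5$. The dimensions of these six spaces are $2,\ 20,\ \ge25,\ \ge20,\ \ge10,\ \ge2$.*

The idea of blowing up a Heisenberg orbit comes from the degree 15 examples. Here a parity count produces five sections that are singular along the orbit. The symmetry forces any double curve of the resulting map to be too large for Halphen's genus bound. The double point formula then excludes isolated singularities.

## 2. Three lemmas

Write $z=[\sigma,\tau]$, which generates the centre of $\mathcal H$.

**Lemma 1.**

(a) *If $z$ acts on a finite-dimensional representation of $\mathcal H$ by a scalar different from 1, then the dimension is divisible by 5.*

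(b) *Let $S$ be a smooth projective surface with an action of $\mathcal H/\langle z\rangle$, and let $f:S\to\mathbb P^4$ be an equivariant morphism. Put $h=f^*\mathcal O(1)$. Then $h\cdot h$ and $\chi(\mathcal O_S)$ are divisible by 5.*

(c) *An integral $\mathcal H$-invariant surface $Y\subset\mathbb P^4$ of degree 20 lies on no hypersurface of degree at most 4.*

*Proof.* (a) The element $\sigma$ permutes the five eigenspaces of $\tau$ cyclically.

(b) By (a), the polynomial $P(k)=\chi(S,kh)$, of degree at most 2, takes values divisible by 5 at $k=1,2,3$. Now
$$h\cdot h=P(1)-2P(2)+P(3),\qquad P(0)=3P(1)-3P(2)+P(3).$$

(c) Suppose the least degree $s$ of a nonzero form vanishing on $Y$ is at most 4. Such forms are irreducible, and by (a) they span a space of dimension at least 5. Bézout's theorem gives $20\le s^2\le16$, a contradiction. ∎

We use Halphen's bound in the form due to Gruson–Peskine and Harris (see [GP] and [MS, Theorem 1.1]). It says that an integral curve of degree $d>6$ in ℙ³ lying on no quadric has arithmetic genus at most $d(d-3)/6+1$. For $d=20$ this gives $p_a\le57$. The lifting argument in the next proof is Roth's [R].

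**Lemma 2.** *If an integral surface $Y\subset\mathbb P^4$ of degree 20 lies on no quadric, its general hyperplane section has arithmetic genus at most 57.*

*Proof.* The general hyperplane section is integral by Bertini's theorem. Suppose its arithmetic genus exceeds 57. Then it lies on a quadric surface, which is unique by Bézout's theorem. A general plane $\Lambda$ meets $Y$ in 20 points, no three collinear. These points therefore lie on a unique conic $q$.

The blow-up of ℙ⁴ along $\Lambda$ is fibred over ℙ¹ by the hyperplanes $\Pi_t\supset\Lambda$. The quadric surfaces in the general fibres sweep out an irreducible divisor $T$ containing $Y\setminus\Lambda$. Its class is $2h+\mu f$, where $h$ is the hyperplane class and $f$ is the fibre class. For every $t$, the fibre $T_t$ is a quadric surface containing the set $Y\cap\Pi_t$.

No $T_t$ contains $\Lambda$. Otherwise the curve $Y\cap\Pi_t$, which has no component in $\Lambda$, would be supported in another plane, and the 20 points would be collinear. Hence $T_t\cap\Lambda=q$ for all $t$.

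Thus $T$ meets the exceptional divisor $\Lambda\times\mathbb P^1$ in $q\times\mathbb P^1$, which forces $\mu=0$. Then $T$ is the pull-back of a quadric containing $Y$, a contradiction. ∎

For a morphism $\varphi:X\to\mathbb P^4$ from a smooth projective surface, put $H=\varphi^*\mathcal O(1)$, $d=H^2$, $K=K_X$, and
$$\nu(\varphi)=d^2-10d-5H\cdot K-K^2+c_2(X).$$
The double point formula says that $\nu(\varphi)=0$ if $\varphi$ is an embedding. We need a converse.

**Lemma 3.** *Suppose that $\varphi$ is finite and birational onto a surface $Y$ with finitely many singular points. If $\nu(\varphi)=0$, then $\varphi$ is a closed embedding.*

*Proof.* Let $Z$ be the blow-up of $X\times X$ along the diagonal, with exceptional divisor $\Delta$. The diagonal of $\mathbb P^4\times\mathbb P^4$ is the zero scheme of a section of $\mathcal O(1)\boxtimes T_{\mathbb P^4}(-1)$. Let $\mathcal F$ be the pull-back of this rank 4 bundle to $Z$. The pulled-back section vanishes on $\Delta$, so it defines a section of $\mathcal F(-\Delta)$.

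Let $B$ be the zero scheme of this last section. Its points are the pairs $x\neq x'$ with $\varphi(x)=\varphi(x')$, together with the tangent directions killed by $d\varphi$. We must show that $B$ is empty. By [F, Theorem 9.3],
$$\deg c_4(\mathcal F(-\Delta))=d^2-\big[(1+H)^5c(T_X)^{-1}\big]_2=\nu(\varphi).$$

The map $\varphi$ is an isomorphism over the smooth locus of $Y$, so $B$ lies over a finite subset of $X\times X$. Each irreducible component of $B$ is therefore a point or a fibre $\mathbb P^1$ of $\Delta\to X$. On such a fibre, $\mathcal F(-\Delta)$ restricts to $\mathcal O(1)^{\oplus4}$.

The top Chern class is the intersection of the normal cone $C_BZ\subset\mathcal F(-\Delta)|_B$ with the zero section [F, §§6.1, 14.1]. This cone has pure dimension 4. Each of its reduced irreducible components is of one of two kinds:

- A whole fibre over a point. It contributes 1.
- A hypersurface cone in the total space of $\mathcal O_{\mathbb P^1}(1)^{\oplus4}$. It is defined by a nonconstant form on $\mathbb P^1\times\mathbb P^3$, say of bidegree $(a,b)$. This form is a section of the pull-back of $\mathcal O_{\mathbb P^1}(a+b)$, so the component contributes $a+b>0$.

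All components occur with positive multiplicity. Hence $B\ne\emptyset$ implies $\nu(\varphi)>0$. ∎

## 3. Proof of Theorem A

Put $L=\ell^{\otimes2}$. Then $\ell\cdot\ell=30$ and $h^0(L)=60$. We also write $\ell$ for its pull-back to $X$. We have $K=E$ and
$$H^2=120-100=20,\qquad H\cdot K=50,\qquad K^2=-25,\qquad c_2(X)=25.\tag{1}$$
The group $G$ acts freely on $X$ by translations. Since $A$ has Picard number one, it is simple. In particular, every irreducible curve on $A$ has geometric genus at least 2.

We use the following standard facts [BL, Chapter 6]. If the translations in $G$ preserve a line bundle $M$, their lifts to $M$ commute up to a pairing $e^M:G\times G\to\mathbb C^*$. This pairing is multiplicative in $M$ and depends only on the class of $M$ in $\mathrm{NS}(A)$. The pairing $e^\ell$ is nondegenerate on $K(\ell)\cong(\mathbb Z/15)^2$, hence on $G$. So $e^L=(e^\ell)^2$ is also nondegenerate on $G$.

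**Lemma 4.** *Every $G$-invariant divisor $D$ on $X$ has class $5a\ell-bE$ with $a,b\in\mathbb Z$. In particular*
$$H\cdot D=50(6a-b).\tag{2}$$
*If $D$ is a nonempty reduced curve with no exceptional component, then $a\ge1$ and*
$$b(b-1)<30a^2.\tag{3}$$

*Proof.* The divisor $\pi_*D$ is $G$-invariant, so its line bundle has trivial pairing on $G$. If its class is $n\ell$, then $(e^\ell)^n=1$ on $G$, so $5\mid n$. The 25 exceptional curves have equal coefficients because $G$ permutes them transitively. This gives the class of $D$, and (2) follows.

In the last case, every component $D_i$ satisfies $D_i\cdot(D_i+K)\ge2$. Hence
$$0<D\cdot(D+K)=25\,(30a^2-b^2+b).\qquad∎$$

### Step 1. Construction of five sections

Lift the involution $-1$ of $A$ to an involution of $\ell$, and let $\iota$ be the induced involution of $L$. It acts trivially on the fibres of $L$ at all sixteen 2-torsion points. The holomorphic Lefschetz formula gives
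$$\operatorname{tr}\big(\iota\mid H^0(L)\big)=16\cdot\tfrac14=4.$$

Every $g\in G$ has a lift $\tilde g$ to $L$ with $\iota\tilde g\iota=\tilde g^{-1}$ and $\tilde g^5=1$. Indeed, any lift satisfies the first relation up to a scalar, which we remove by rescaling. Then $\tilde g^5$ is a scalar equal to its own inverse, and we replace $\tilde g$ by $-\tilde g$ if necessary.

Let $\sigma,\tau$ be such lifts of a basis of $G$. Their commutator is a primitive fifth root of unity, so $\mathcal H^e$ acts on $L$. Let $W\subset H^0(L)$ be the subspace fixed by $\tau$. Then
$$H^0(L)=\bigoplus_{i\in\mathbb Z/5}\sigma^iW,\qquad \dim W=12,\qquad \iota(\sigma^iW)=\sigma^{-i}W.$$
It follows that $\iota$ has trace 4 on $W$. Its fixed subspace $W^+\subset W$ therefore has dimension 8.

Impose the following linear conditions on $w\in W^+$:

- $w$ vanishes at $0$ (one condition);
- $\sigma w$ vanishes to order at least 2 at $0$ (three conditions);
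- $\sigma^2w$ vanishes to order at least 2 at $0$ (three conditions).

These are seven conditions on an eight-dimensional space, so there is a solution $w\ne0$.

Put $s_i=\sigma^iw$ for $i\in\mathbb Z/5$. These sections lie in distinct eigenspaces of $\tau$, and $\iota s_i=s_{-i}$. They thus span a five-dimensional space $U$, on which $\mathcal H^e$ acts as in §1 for a suitable $\zeta$.

In an $\iota$-invariant trivialization of $L$ near $0$, the section $s_0$ is an even function vanishing at $0$. So it vanishes there to order at least 2. The same holds for $s_1$ and $s_2$ by construction, and for $s_{-1}$ and $s_{-2}$ by applying $\iota$. By $\mathcal H$-invariance, every section in $U$ vanishes to order at least 2 at every point of $G$. Hence
$$U\subset H^0(X,H).$$

### Step 2. The system $U$ defines a finite morphism

The fixed divisor $F$ of $U$ on $X$ is $G$-invariant, so $\pi_*F$ has class $5a\ell$ with $a\geq0$. The class $(2-5a)\ell$ is effective, so $a=0$. Thus $F=cE$ with $c\ge0$. The moving part has self-intersection $120-25(2+c)^2$, which must be nonnegative. Hence $c=0$.

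The base locus is therefore finite, with at most $H^2=20$ points. It is also a union of $G$-orbits, each of which has 25 points. So it is empty.

We obtain an $\mathcal H^e$-equivariant morphism $\varphi:X\to\mathbb P^4$ with nondegenerate image $Y$. It contracts no exceptional curve, since these have $H$-degree 2. If it contracted another curve, the union of the $G$-translates of that curve would have $b=6a$ by (2). Then $b(b-1)=36a^2-6a\ge30a^2$, contradicting (3). So $\varphi$ is finite and $H$ is ample.

### Step 3. The morphism is birational onto $Y$

Let $S$ be the minimal resolution of the normalization of $Y$. The action of $G$ lifts to $S$, so $5\mid\chi(\mathcal O_S)$ by Lemma 1(b). Since $X$ dominates $S$, we have $p_g(S)\le1$. If $q(S)$ were zero, $\chi(\mathcal O_S)$ would be 1 or 2. Hence $q(S)>0$.

The map $A\dashrightarrow S\to\operatorname{Alb}S$ is thus nonconstant. Up to translation it is a homomorphism, and its kernel $N$ is finite because $A$ is simple. We get inclusions of function fields
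$$\mathbb C(A)^N\subset\mathbb C(Y)\subset\mathbb C(A).$$
By Galois theory, $\mathbb C(Y)=\mathbb C(A)^{N'}$ for a group of translations $N'\subset N$.

The rational map $\varphi\circ\pi^{-1}$ is invariant under $N'$. Its indeterminacy locus is exactly $G$, because no exceptional curve is contracted. So $N'$ preserves the set $G$, which means $N'\subset G$.

An element of $N'$ then acts on ℙ⁴ and fixes the irreducible nondegenerate surface $Y$ pointwise. It must act trivially on ℙ⁴. Since $G$ acts faithfully on ℙ⁴, we conclude that $N'=0$. Thus $\varphi$ is birational onto $Y$, and $\deg Y=20$.

### Step 4. The singular locus of $Y$ is finite

Suppose not. Let $D\ne0$ be the reduced union of all curves on $X$ mapping into $\operatorname{Sing}Y$. It is $G$-invariant and $H$ is ample, so (2) gives
$$H\cdot D\ge50.$$

Let $C'$ be a general hyperplane section of $Y$, and let $C\subset X$ be its preimage. By Bertini's theorem:

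- $C$ is smooth and irreducible, of genus 36 by (1);
- $C'$ is integral, with normalization $C$;
- $C$ meets $D$ in $H\cdot D$ distinct points.

Each point of $C\cap D$ maps to a singular point of $Y$. Its image is also singular on $C'$, since $C'$ is a Cartier divisor on $Y$. A curve singularity with $r$ branches has $\delta$-invariant at least $\max(1,r-1)\ge r/2$. Therefore
$$p_a(C')\ge36+\tfrac12\cdot50=61.$$
But $Y$ lies on no quadric by Lemma 1(c), so Lemma 2 gives $p_a(C')\le57$. This is a contradiction.

### Step 5. The morphism is an embedding

By (1),
$$\nu(\varphi)=400-200-250+25+25=0.$$
Lemma 3 shows that $\varphi$ is a closed embedding.

By Severi's theorem [S], every smooth nondegenerate surface in ℙ⁴ other than the projected Veronese surface is linearly normal. Hence $H^0(X,H)=U$. The remaining invariants follow from (1) and from the fact that $X$ is birational to $A$. This proves Theorem A. ∎

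## 4. Proof of Theorem B

Let $\pi:X\to A$ be the map to the minimal model, let $H=\mathcal O_X(1)$, and put $G=\mathcal H/\langle z\rangle$. The representation of $\mathcal H$ on the coordinates is irreducible, so $X$ is nondegenerate. Hence $G\rtimes\langle\iota\rangle$ acts faithfully on $X$, and therefore on $A$.

By Lemma 1(b), the degree of $X$ is $d=5e$ for an integer $e$. The bound $d\le52$ of [DS] gives $e\le10$.

**The group $G$ acts by translations.** Each $g\in G$ is conjugate to $g^{-1}$ under $\iota$. If its linear part were nontrivial, the eigenvalues would be $\xi,\xi^{-1}$ for a primitive fifth root of unity $\xi$. Its trace on $H^1(A,\mathbb Z)$ would then be the irrational number $2(\xi+\xi^{-1})$, which is impossible.

**The double point formula.** Write $\pi$ as a sequence of point blow-ups, whose centres may be infinitely near. For a centre $p$, let $m(p)\ge1$ be the $H$-degree of its total exceptional divisor on $X$. If there are $n$ centres, then $H\cdot K=\sum m(p)$ and $c_2(X)=-K^2=n$. The double point formula becomes $d(d-10)=\sum_p(5m(p)-2)$. Since $G$ permutes the centres freely,
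$$e(e-2)=\sum_{G\text{-orbits of centres}}(5m(p)-2).\tag{4}$$
In particular $e\ge2$.

**The fixed locus of $\iota$.** The fixed locus of $\iota$ in ℙ⁴ is the disjoint union of a plane $\mathbb P^2_+$ and a line. The fixed scheme of $\iota$ on $X$ is smooth. So the nonempty scheme $X\cap\mathbb P^2_+$ is the disjoint union of $n_+$ reduced points and a smooth plane curve $\Gamma$, possibly empty, of degree $c$.

The two equations of $\mathbb P^2_+$ give two sections of $H-\Gamma$ whose common zero scheme consists of the $n_+$ points. Thus $(H-\Gamma)^2=n_+$, that is,
$$d=n_++2c-\Gamma^2.\tag{5}$$

Order the blow-ups so that each step blows up one $\iota$-orbit. A centre fixed by $\iota$ is of one of two types.

- **Type I:** an isolated fixed point. Blowing it up replaces it by a pointwise fixed rational curve of self-intersection $-1$.
- **Type II:** a point on a pointwise fixed curve. Blowing it up lowers the self-intersection of that curve by one and creates one isolated fixed point.

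Let $r$ and $k$ be the numbers of centres of types I and II. These centres lie in distinct $G$-orbits. Indeed, if $x$ and $x+g$ are both fixed points of $\iota$ on $A$, with $g\in G$, then $g=-g$ and so $g=0$.

The involution $\iota$ has a fixed point on $A$ and inverts $G$. Its linear part therefore either has eigenvalues $(1,-1)$ or equals $-1$.

**Case 1: eigenvalues $(1,-1)$.** The fixed locus on $A$ is a nonempty disjoint union of elliptic curves. Their proper transforms must lie in $\mathbb P^2_+$. So there is exactly one, and its proper transform is $\Gamma$, with $c=3$. If $k_\Gamma$ centres lie on this curve, (5) reads
$$d-6=k_\Gamma+n_+.$$

Only centres of type II contribute to the right side, and each contributes at most 2. A centre with $m(p)=1$ contributes at most 1. To see this, note that its exceptional curve is a line which is not pointwise fixed, and so meets $\mathbb P^2_+$ at most once. If the centre lies on $\Gamma$, the new isolated fixed point therefore lies outside $\mathbb P^2_+$.

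Each centre thus contributes at most $(5m(p)-2)/3$. By (4),
$$3(5e-6)\le e(e-2).$$
This fails for $2\le e\le15$, so Case 1 does not occur.

**Case 2: linear part $-1$.** There are 16 fixed points on $A$. Every fixed curve on $X$ comes from a centre of type I and is rational, so $c\le2$. Also $n_+\le16-r+k$. If $\Gamma\neq\emptyset$, then $r\ge1$ and $-\Gamma^2\le1+k$. Whether or not $\Gamma$ is empty, (5) gives
$$d\le20+2k.$$

Let $F$ be the fixed curve arising from a centre $p$ of type I, and suppose $k_F$ centres lie on it. Then $1\le H\cdot F\le m(p)-k_F$. So $p$ contributes at least $5k_F+3$ to (4). Each centre of type II contributes at least 3, and $\sum_F k_F=k$. Hence
$$e(e-2)\ge8k\ge4(5e-20).$$
This fails for $5\le e\le17$. We conclude that $e\in\{2,3,4\}$.

**The case $d=20$.** The left side of (4) is 8, and the possible summands are $3,8,13,\dots$. So there is exactly one orbit of centres, and it has $m=2$. This orbit is $\iota$-invariant and has odd cardinality, so it contains a fixed point, which we take as origin. Then $X$ is the blow-up of $G\subset A$, and $H=\pi^*L(-2E)$ for an ample symmetric line bundle $L$ with $L\cdot L=120$.

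The exceptional curve over $0$ is a pointwise fixed conic, so it equals $\Gamma$. By (5), $n_+=15$. Thus all fixed points of $\iota$ on $X$ lie in $\mathbb P^2_+$. Since $\iota$ acts trivially on $\mathcal O(2E)$ along the fixed locus, it acts trivially on the fibres of $L$ at all sixteen 2-torsion points.

The semicharacter in the Appell–Humbert data of $L$ is therefore trivial, and the associated alternating form is even (see [BL, Chapters 2 and 4]). Hence $L=\ell^{\otimes2}$ with $\ell$ symmetric. As $\ell\cdot\ell=30$, the type of $\ell$ is $(1,15)$. Finally, $G$ preserves $L$, so it is the 5-torsion subgroup of $K(L)$, which equals that of $K(\ell)$. ∎

## 5. Proof of Proposition C

We return to the notation of §3. By Lemma 1(c), $X$ lies on no quartic.

We have $H^2(\mathcal I_X(k))\cong H^1(X,kH)$. This vanishes for $k<0$ by Kodaira vanishing, and has dimension 2 for $k=0$. For $k\ge1$ the divisor $K-kH$ is not effective, so Riemann–Roch gives
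$$h^1(kH)=h^0(kH)-10k^2+25k.$$
Now $h^0(H)=5$, and $h^0(kH)\ge15,35,70$ for $k=2,3,4$ because $X$ lies on no quartic. This proves the assertions for $k\le4$.

**The case $k=5$.** The centre of $\mathcal H$ acts trivially on $\mathcal O_X(5)$, and $G$ acts freely on $X$. So the $G$-invariant part of the virtual representation $H^0(5H)-H^1(5H)$ has dimension $125/25=5$.

The involution $\iota$ fixes no nontrivial character of $G$. Its trace on the invariant part is therefore its trace on the whole virtual representation. Its fixed locus consists of 15 points and the conic $E_0$ over the origin, and it acts trivially on $H$ there. The holomorphic Lefschetz formula gives the trace
$$\frac{15}4+\frac{5H\cdot E_0}{2}-\frac{K\cdot E_0}{4}=9.$$
So the even and odd $G$-invariant parts have virtual dimensions $7$ and $-2$.

The odd part gives $h^1(5H)\ge2$. The even part gives at least seven independent invariant sections of $5H$. The space of $\mathcal H$-invariant quintic forms has dimension 6 [HM], so $H^1(\mathcal I_X(5))\ne0$.

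**The case $k\ge6$.** Put $M=6H-K\equiv12\ell-13E$, so that $M^2=95$. We claim that $M$ is nef. It is positive on the exceptional curves. If it were negative on another irreducible curve, the union $D\equiv5a\ell-bE$ of the $G$-translates of that curve would satisfy
$$M\cdot D=25(72a-13b)<0.$$

For $a=1,\dots,6$ this gives $b\ge6,12,17,23,28,34$ respectively. In each case $b(b-1)\ge30a^2$. For $a\ge7$ it gives
$$b(b-1)\ge\frac{(72a+1)(72a-12)}{169}\ge30a^2.$$
Both conclusions contradict (3), so $M$ is nef.

Hence $kH-K=M+(k-6)H$ is nef and big for $k\ge6$. Kawamata–Viehweg vanishing gives $H^1(X,kH)=0$. ∎
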